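\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Precise smoothing effect and Strichartz estimates\\ in the exterior of convex obstacles}
\author{Claude}
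\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
A Schr\"odinger wave packet of frequency $\lambda$ stays near a non-trapping obstacle for a time of order $1/\lambda$. This is the source of the local smoothing effect \cite{BGT1}. In a thin collar of the boundary the time should be shorter, in proportion to the longest piece of ray that fits in the collar. Ivanovici \cite{Iv07} confirmed this outside a ball of $\R^3$, where a collar of width $\lambda^{-\alpha}$, $0\le\alpha<2/3$, yields an extra factor $\lambda^{-\alpha/4}$. She deduced Strichartz estimates with a loss of $\frac4{5p}+\epsilon$ derivatives. Blair \cite{Bl17} extended the gain to strictly convex obstacles and $\alpha\le2/3$. In this article we find the exact gain for every smooth convex obstacle, and we prove all the Euclidean Strichartz estimates outside it.

Let $d\ge2$, let $\Theta\subset\R^d$ be compact and convex, with non-empty interior and $C^\infty$ boundary $\Gamma$, and let $\Omega=\R^d\setminus\Theta$. The curvature of $\Gamma$ is allowed to vanish to any order. We denote by $\Delta_B$, $B\in\{D,N\}$, the Dirichlet or Neumann Laplacian on $\Omega$, and by $s(x)$ the signed distance to $\Gamma$, positive in $\Omega$. Set
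\[
\Omega_\delta=\{0\le s\le\delta\},\qquad L(\delta)=\text{length of the longest segment contained in }\Omega_\delta .
\]
\begin{thm}\label{thm1}
Let $\psi\in C_0^\infty((0,\infty))$ and $C_0>0$. If $\lambda\ge1$, $0<\delta\le1$ and $L(\delta)\le C_0\lambda\delta^2$, then
\begin{equation}\label{smooth}
\Big\|e^{it\Delta_B}\psi\Big(\frac{-\Delta_B}{\lambda^2}\Big)u_0\Big\|_{L^2(\R\times\Omega_\delta)}\le C\Big(\frac{L(\delta)}{\lambda}\Big)^{1/2}\|u_0\|_{L^2(\Omega)},
\end{equation}
with $C$ independent of $\lambda,\delta,u_0$. If $\psi(1)\neq0$ and $\lambda$ is large, the norm of this operator is also bounded below by $C^{-1}(L(\delta)/\lambda)^{1/2}$.
\end{thm}
Under positive curvature $L(\delta)\simeq\delta^{1/2}$, and we recover the gain of \cite{Iv07,Bl17}. For $\Theta=\{\sum x_j^m\le1\}$, $m$ even, the gain is $\lambda^{-\alpha/(2m)}$ for $\alpha\le m/(2m-1)$. The condition on $\delta$ says that a packet of width $\delta$ does not spread over the distance $L(\delta)$. We do not treat thinner collars.

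\begin{dfn}
A pair $(p,q)$ is admissible if $2\le p\le\infty$, $2\le q<\infty$ and $\frac2p+\frac dq=\frac d2$.
\end{dfn}
\begin{thm}[Strichartz estimates]\label{thm2}
For $B\in\{D,N\}$ and every admissible pair, including the endpoint $(2,\frac{2d}{d-2})$ when $d\ge3$,
\begin{equation}\label{stri}
\|e^{it\Delta_B}u_0\|_{L^p(\R;L^q(\Omega))}\le C\|u_0\|_{L^2(\Omega)} .
\end{equation}
\end{thm}
Among smooth connected obstacles, convexity is also necessary for \eqref{stri}; see Proposition \ref{nec}. Theorem \ref{thm2} gives access to the mass-critical nonlinear equation.
\begin{thm}[Global existence]\label{thm3}
If $\|u_0\|_{L^2(\Omega)}$ is small, the problem $(i\partial_t+\Delta_B)u=\pm|u|^{4/d}u$, $u(0)=u_0$, has a unique solution in $C(\R;L^2)\cap L^{2+4/d}(\R\times\Omega)$, and this solution scatters in $L^2$.
\end{thm}

For strictly convex obstacles and Dirichlet conditions, \eqref{stri} was proved for $p>2$ by Ivanovici \cite{Iv10}. Ivanovici and Lebeau \cite{IL} obtained the dispersive estimate, hence the endpoint, for $d=3$, and showed that dispersion fails outside a ball for $d\ge4$. For Neumann conditions and strictly convex obstacles, Blair \cite{Bl14,Bl17} proved scale-invariant estimates when $\frac2p+\frac dq<\frac d2$, and predicted that this restriction could be lifted. Without positive curvature, the estimates of Blair, Smith and Sogge \cite{BSS} cover a smaller range. To our knowledge, Theorem \ref{thm2} is new in three respects: Neumann conditions, the endpoint for $d\ge4$ (both already for a ball), and vanishing curvature.

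We use no diffractive parametrix. On a time interval of length $1/\lambda$ the solution differs from one free wave by an outgoing wave, and from another by an incoming wave. By convexity, these differences extend holomorphically in $s$ to opposite sectors. Cauchy's formula then expresses the solution through a Hilbert transform of free waves and through integrals along two complex rays, on which the equation is parabolic. Complex scaling up to the boundary comes from the theory of resonances \cite{HL,SZ}, as does its combination with a wave packet transform on $\Gamma$ \cite{SZ,Jin}. The bounds on the rays rest on one-dimensional trace estimates, in the spirit of Tataru \cite{Ta}, which we prove for an arbitrary nonnegative curvature profile. They involve a critical radius like that of Shen \cite{Sh}. The use of local smoothing to glue short-time estimates follows \cite{ST,BGT1}.

Section \ref{s2} establishes the representation formula and Section \ref{s3} proves Theorem \ref{thm1}. Section \ref{s4} deals with the region away from the obstacle and with low frequencies. Section \ref{s5} proves Theorem \ref{thm2} and Section \ref{s6} contains the applications. The one-dimensional estimates are proved in the Appendix, which is independent of the other proofs.

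\section{Precise smoothing effect}\label{s2}
\subsection{Preliminaries}
Throughout, $\|u_0\|_{L^2}=1$, $u=e^{it\Delta_B}\psi(-\Delta_B/\lambda^2)u_0$, $h=1/\lambda$, and $(p,q)$ is admissible with $q>2$. Norms without subscript are $L^2$ norms or operator norms. We use four known facts.

\begin{itemize}
\item[(a)] Since $\Theta$ is non-trapping, $\|\chi(-\Delta_B-\mu^2\mp i0)^{-1}\chi\|\lesssim\mu^{-1}$ for $\chi\in C_0^\infty(\R^d)$ and $\mu$ bounded away from $0$ (\cite{MS}, \cite[Thm.~4.43]{DZ}). As in \cite{BGT1}, this gives
\begin{equation}\label{ls}
\sum_{|\alpha|\le2}h^{|\alpha|}\|\chi\partial^\alpha u\|_{L^2(\R\times\Omega)}\lesssim h^{1/2},\qquad\lambda\ge1 .
\end{equation}
\item[(b)] Estimate \eqref{stri} holds on $\R^d$ \cite{KT}. If $F$ is supported in a fixed ball in $x$, then
\begin{equation}\label{ik}
\Big\||D|^{1/2}\int_0^te^{i(t-\tau)\Delta}F(\tau)\,d\tau\Big\|_{L^pL^q}\lesssim\|F\|_{L^2L^2}.
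\end{equation}
For $p>2$ this follows from free local smoothing and \cite{CK}. For $p=2$ see \cite[Lemma 3]{IK} and \cite{DFVV}.
\item[(c)] Let $p_0=pd/(d-1)>2$. On the span of the eigenfunctions of $-\Delta_\Gamma$ with eigenvalue at most $Ch^{-2}$, one has $\|e^{ith\Delta_\Gamma}f\|_{L^{p_0}(0,1;L^q(\Gamma))}\lesssim h^{-1/p_0}\|f\|$ \cite[Prop.~2.9]{BGT2}. By the embedding $V^2\subset U^{p_0}$ \cite[\S2]{HHK}, continuous functions $M$ from an interval $J\subset[0,1]$ to this span satisfy
\begin{equation}\label{v2}
\|M\|_{L^{p_0}(J;L^q(\Gamma))}\lesssim h^{-1/p_0}\|e^{-ith\Delta_\Gamma}M\|_{V^2(J)} .
\end{equation}
Here $\|m\|_{V^2}^2=\sup\|m\|^2+\sup_{t_0<t_1<\cdots}\sum\|m(t_{k+1})-m(t_k)\|^2$.
\item[(d)] The heat kernel of $\Delta_B$ has Gaussian upper bounds \cite{GS}. By \cite{DOS}, for a dyadic partition of unity, $\|f\|_{L^q}^2\lesssim\sum_{j\in\mathbb Z}\|\psi(-4^{-j}\Delta_B)f\|_{L^q}^2$. Moreover, exteriors of convex sets satisfy a uniform cone condition. So the Gagliardo--Nirenberg inequality gives, uniformly in $\Theta$,
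\begin{equation}\label{gn}
\|f\|_{L^pL^q}\lesssim\|f\|_{L^2H^1}+\|f\|_{L^\infty L^2}.
\end{equation}
\end{itemize}

Let $\nu$ be the outer normal of $\Theta$ and $\kappa=d\nu\ge0$ the shape operator. Fix $s_0\in(0,1)$ so small that $x=y+s\nu(y)$, $y\in\Gamma$, defines coordinates with $1+s\kappa\ge\frac12$ for $s\ge-3s_0$. Then
\[
\Delta=\partial_s^2-G(s)+\text{first order terms},\qquad G(s)=-\operatorname{div}_\Gamma\big((1+s\kappa)^{-2}\nabla_\Gamma\big),
\]
and all coefficients grow at most polynomially in $s$.

\begin{lemma}\label{geom}
(i) $L(\delta)\gtrsim\delta^{1/2}$ for $\delta\le1$. (ii) For $M\ge1$, a segment on which $s\ge-s_0$ and $|s|\le M\delta$ has length at most $2ML(\delta)$. (iii) A geodesic arc of $\Gamma$ of length $2L(\delta)$ has total curvature $\int\la\kappa\dot\gamma,\dot\gamma\ra\ge\delta/(2L(\delta))$.
\end{lemma}
\begin{proof}
For (i), take a tangent segment. For (ii), let $x_0$ minimize $s$ on the segment, and translate the segment by $-s(x_0)\nabla s(x_0)$. It now contains a point $y_0\in\Gamma$, lies in the half-space $\nu(y_0)\cdot(x-y_0)\ge0$, and satisfies $s\le2M\delta$. Since $s$ is convex, contracting it about $y_0$ by the factor $1/(2M)$ brings it into $\Omega_\delta$. For (iii), an arc of length $l$ and total curvature $\theta$ stays within $l\theta$ of its initial tangent segment. Thus $l\le L(l\theta)$.
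\end{proof}

Take $\chi\in C_0^\infty((-2,2))$ equal to $1$ on $[-1,1]$, and set
\[
\tilde u=\chi(s)\,m_B\,u,\qquad m_D=1+\tfrac s2\operatorname{tr}\kappa,\qquad m_N=1 .
\]
Then $\tilde u$ satisfies the boundary condition, and $(i\partial_t+\partial_s^2-G)\tilde u$ is a compactly supported first order operator applied to $u$. For $b\in C_0^\infty(\R)$, the operator $\beta=b(-h^2\Delta_\Gamma)$ is semiclassical pseudodifferential \cite{Zw}. Hence, for some $C$,
\begin{equation}\label{comm}
\|[\partial_s^kG(s),\beta]\|\lesssim h^{-1}\la s\ra^C,\qquad k=0,1 .
\end{equation}
\begin{lemma}\label{easy}
There are $c_1,C_1>0$ such that:

(i) if $b=1$ on $[0,C_1]$, then $\lambda\|(1-\beta)\tilde u\|_{L^2L^2}+\|(1-\beta)\tilde u\|_{L^2H^1}\lesssim h^{1/2}$;

(ii) if $\supp b\subset(-\infty,c_1]$, then $\sup_s\|\beta\tilde u(s)\|^2_{L^2(\R\times\Gamma)}\lesssim h$.
\end{lemma}
\begin{proof}
Let $w$ be $(1-\beta)\tilde u$ or $\beta\tilde u$. By \eqref{ls} and \eqref{comm}, $f=(i\partial_t+\partial_s^2-G)w$ has $\|f\|\lesssim\lambda^{1/2}$. The spectrum of $w$ with respect to $i\partial_t$ lies in $\lambda^2\supp\psi$.

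In case (i), $\|\partial_sw\|^2+\la Gw,w\ra\le C\lambda^2\|w\|^2+\|f\|\|w\|$ and $\la Gw,w\ra\gtrsim\|\nabla_\Gamma w\|^2\ge C_1\lambda^2\|w\|^2$. It suffices to take $C_1$ large.

In case (ii), let $E(s)=\|\partial_sw\|^2+\la(i\partial_t-G(s))w,w\ra$, with norms in $L^2(\R\times\Gamma)$. Then $E(2)=0$ and $E'=2\Re\la f,\partial_sw\ra-\la G'w,w\ra$, so $E\lesssim\lambda$ by \eqref{ls}. As $G(s)\le G(0)$, we have $E(s)\gtrsim\lambda^2\|w(s)\|^2$ for small $c_1$.
\end{proof}

\subsection{Estimates in a small neighborhood of the boundary}
Let $h$ be small. Fix real functions $b_0,b_1,b_2\in C_0^\infty(\R)$, each equal to $1$ near the support of the previous one, and put $\beta_j=b_j(-h^2\Delta_\Gamma)$. Let $\cH$ be the finite-dimensional span of the eigenfunctions of $-h^2\Delta_\Gamma$ with eigenvalue at most $\max\supp b_2$. On $\cH$ define
\[
G_h(s)=G(0)+\beta_2\big(G(s)-G(0)\big)\beta_2,\qquad \cG(\sigma)=hG_h(h^{1/2}\sigma),\qquad\cL=-\partial_\sigma^2+\cG(\sigma).
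\]
For $s\le-s_0$ we replace the argument of $G$ by a smooth nondecreasing function of $s$, with values in $[-2s_0,-s_0]$ and constant for $s\le-2s_0$. On $\R$, $\cG$ is self-adjoint and
\begin{equation}\label{G}
\|\cG\|\lesssim h^{-1},\qquad \cG'\le0,\qquad\|\cG''\|\lesssim1 .
\end{equation}
It extends holomorphically to $\Re z>-1$ with the same norm bounds. Since $\kappa\ge0$,
\begin{equation}\label{diss}
\Im\la\cG(z)f,f\ra\le0\qquad\text{for }0\le\arg z\le\pi/2 .
\end{equation}
Let $\cL_B$ be the realization of $\cL$ on $L^2(\R_+;\cH)$ with boundary condition $B$. A \emph{free solution} is a solution of $i\partial_tV=\cL V$ on the whole line with values in $H^\infty(\R;\cH)$. Primes denote derivatives in the normal variable. Put $\|f\|_\cX=\|f\|+h^{1/2}\|f'\|$. By conservation of mass and energy and by \eqref{G}, both flows are bounded for this norm, uniformly in $t$ and $h$.

The \emph{rescaled form} of $f(t,s,y)$ is $h^{1/4}f(ht,h^{1/2}\sigma,y)$. Rescaling preserves spatial $L^2$ norms. It multiplies $L^2L^2$ norms by $h^{-1/2}$ and $L^pL^q$ norms by $h^{-1/p_0}$. Fix $\vartheta\in C_0^\infty((0,1))$ with $\sum_n\vartheta(t-n/2)=1$.

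\begin{lemma}\label{red}
(i) Let $U_n$ be $\vartheta(t)$ times the rescaled form of $\beta_0\tilde u(\cdot+nh/2)$. Then
\[
U_n(t)=-i\int_0^t\beta_1e^{-i(t-\tau)\cL_B}F_n(\tau)\,d\tau,\qquad\sum_n\|F_n\|_{L^1(0,1;\cX)}^2\lesssim1,
\]
where $F_n(\tau)$ belongs to the form domain of $\cL_B$.

(ii) Let $V$ be a free solution with $\|V(0)\|_\cX\lesssim1$. Let $\chi_1(s)$ be supported in $(-s_0,\infty)$, with $|\chi_1^{(k)}|\lesssim\la s\ra^{-N}$ for $k\le2$ and $N$ large. The function $v$ on $\R\times\R^d$ whose rescaled form is $\chi_1(h^{1/2}\sigma)\beta_1V$ satisfies
\[
\|v(0)\|+\|(i\partial_t+\Delta)v\|_{L^1(0,h;L^2(\R^d))}\lesssim1 .
\]
\end{lemma}
\begin{proof}
For $j=0,1$ and $s\ge-s_0$ we have $(G_h-G)\beta_j=-(1-\beta_2)[G,\beta_j]$. So $G_h\beta_j-\beta_jG$ and its adjoint obey the bounds \eqref{comm}. First order terms are also $O(h^{-1})$, and (ii) follows.

For (i), let $F_n=(i\partial_t-\cL)U_n$. Its $L^2\cX$ norm is bounded by $h^{-1/2}$ times the left side of \eqref{ls}, taken on a time interval of length $h$. Also $U_n=\beta_1U_n$. In the Dirichlet case $F_n$ vanishes at $\sigma=0$, since on $\Gamma$ we have $\partial_s^2\tilde u=\partial_s^2u+\operatorname{tr}\kappa\,\partial_su=\Delta u=0$.
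\end{proof}

For real $\varphi\in C_0^\infty(\R)$, set $\omega=(1+2\int_{-\infty}^x\varphi^2)^{1/2}$ and $\tilde\varphi=\varphi/\omega$. Then
\begin{equation}\label{id}
\omega'=\varphi\tilde\varphi,\qquad2\omega'f'+\omega''f=\tilde\varphi\,(2\partial_x-\tilde\varphi^2)(\varphi f).
\end{equation}
\begin{lemma}\label{unit}
Free solutions satisfy $\|\varphi V\|_{L^2(-1,2;H^{1/2})}\lesssim\|V(0)\|$.
\end{lemma}
\begin{proof}
Take a real $n\in C_0^\infty(\R)$ and an odd function $m$ with $m'=n^2$ and $m(+\infty)=1$. With $g=\omega V$,
\[
\frac d{dt}\la m(D)g,g\ra=\la i[\cG,m(D)]g,g\ra+2\Im\la2\omega'V'+\omega''V,m(D)g\ra .
\]
By \eqref{id}, the last term equals $4\la Dm(D)\varphi V,\varphi V\ra+O(\|V\|^2)$. Since $x\check m(x)$ is a Schwartz function, Taylor's formula and $\|\cG''\|\lesssim1$ give
\[
i[\cG,m(D)]=-\cG'n(D)^2+O(1)=-n(D)\cG'n(D)+O(1)\ge-C .
\]
It remains to integrate in $t$.
\end{proof}

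We now diagonalize the curvature term. There are a measure space $Z$, a map $\pi:Z\to T^*\Gamma$ and an isometry $\cT:L^2(\Gamma)\to L^2(Z)$ such that $\cT^*(b\circ\pi)\cT=\Op_h(b)+O(h)$ for $b\in C_0^\infty(T^*\Gamma)$. To construct it, take a partition $\sum\chi_i^2=1$ and apply the FBI transform \cite[Ch.~13]{Zw} to each half-density $\chi_if$ in a chart. Expanding the square of the norm gives
\begin{equation}\label{fbi}
\cT\Op_h(b)=(b\circ\pi)\cT+O(h^{1/2}).
\end{equation}
We have $-\cG'(0)=h^{-1/2}(\Op_h(b)+O(h))$ with $b(y,\eta)=2b_2(|\eta|^2)^2\la\kappa\eta,\eta\ra\ge0$. Let $\phi_t$ be the Hamilton flow of $|\eta|^2$, and put
\[
\cT_t=\cT e^{-ith\Delta_\Gamma},\qquad a_\zeta(t)=1+h^{-1/2}b(\phi_t(\pi\zeta))\ge1,\qquad\zeta\in Z .
\]
Egorov's theorem, \eqref{fbi} and \eqref{G} show that, for $|t|\le2$ and for $z$ real or $\Re z\ge0$,
\begin{equation}\label{diag}
\cT_t\big(\cG(z)+h\Delta_\Gamma\big)=-z\,a_\zeta(t)\,\cT_t+O(\la z\ra^2)\qquad\text{from }\cH\text{ to }L^2(Z).
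\end{equation}

For a smooth bounded function $a\ge1$ on $\R$, let $P_a=i\partial_t+\partial_\sigma^2+a(t)\sigma$. Define the critical radius $r(t)$ by
\begin{equation}\label{r}
r(t)\int_{t-r(t)^2}^{t+r(t)^2}a=1,\qquad\text{and put }\bar r=\sup_tr(t)\le1 .
\end{equation}
For smooth $v$ supported in $[-1,2]\times[-5,5]$, let
\[
N(v)=\|v\|_{L^2H^{1/2}}+\inf\big(\|F_0\|_{L^2L^2}+\|F_1\|_{L^2H^{-1/2}}\big),
\]
the infimum being over $P_av=F_0+F_1$ with $F_1$ supported in $4\le|\sigma|\le5$. If $V$ is a free solution, let $v_\zeta$ be $(\cT_tV)(\zeta)$ multiplied by a fixed product cutoff, supported in that rectangle and equal to $1$ on $[0,1]\times[-4,4]$. Lemma \ref{unit} and \eqref{diag} give, with $a=a_\zeta$,
\begin{equation}\label{Nv}
\int_ZN(v_\zeta)^2\,d\zeta\lesssim\|V(0)\|^2 .
\end{equation}

Finally let $k(z)=e^{-(\log z)^2}$ and, for $\sigma>0$,
\[
\cK f(\sigma)=\frac1{2\pi i}\,\mathrm{p.v.}\!\int_0^\infty\frac{k(x/\sigma)}{x-\sigma}f(x)\,dx,\qquad
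\cC f(\sigma)=-\frac{e^{i\pi/4}}{2\pi i}\int_0^\infty\frac{k(e^{i\pi/4}\rho/\sigma)}{e^{i\pi/4}\rho-\sigma}f(\rho)\,d\rho .
\]
In the variable $\log\sigma$ these are convolutions whose kernels have Gaussian decay. The second kernel is smooth, and the first has a single Hilbert singularity. So both operators are bounded on $L^q(\la\sigma/R\ra^{-N}d\sigma)$ for $1<q<\infty$ and every $N$, uniformly in $R>0$.

\begin{prop}\label{rep}
Let $U=e^{-it\cL_B}U_0$, where $U_0$ is in the domain of every power of $\cL_B$ and $\|U_0\|_\cX\le1$. For $0\le t\le1$ and $\sigma>0$,
\begin{equation}\label{formula}
U(t)=\tfrac12(V_++V_-)(t)+\cK(V_--V_+)(t)+\cC W_+(t)+\overline{\cC W_-(1-t)} .
\end{equation}
Here $V_\pm$ are free solutions with $\|V_\pm(0)\|_\cX\lesssim1$. The functions $W_\pm$ are $\cH$-valued, and $\bW=\cT_tW_\pm$ satisfies
\begin{gather}
\partial_t\bW-\bW''+e^{-i\pi/4}a_\zeta(t)\rho\,\bW=\cE,\label{ray}\\
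\|\cE\|+\|\bW'\|+\|\sqrt{a_\zeta\rho}\,\bW\|+\|\bar r_\zeta^{\,-1}\bW\|\lesssim1\quad\text{in }L^2((0,1)\times\R_+\times Z).\label{rayest}
\end{gather}
\end{prop}
Such $U_0$ are dense in the form domain. The estimates that we deduce from \eqref{formula} therefore apply in Lemma \ref{red}(i).

\begin{proof}
Let $E$ be an extension operator from $\R_+$ to $\R$ that is bounded on every $H^k$, $k\ge0$. Define the free solutions by $V_+(0)=EU(0)$ and $V_-(1)=EU(1)$, and put $w_\pm=U-V_\pm$. The function $\overline{w_-(1-t)}$ plays the role of $w_+$ for the solution $\overline{U(1-t)}$. So it suffices to study $w=w_+$.

\emph{Holomorphic extension.} In this step constants may depend on $h$ and $U_0$. The function $w$ vanishes to infinite order at $t=0$, and all its derivatives are bounded in $L^2(\R_+;\cH)$. For $\Im\tau=1$, the transform $\hat w(\tau)=\int_0^\infty e^{it\tau}w\,dt$ is rapidly decreasing in $\tau$ and solves $(\cL-\tau)\hat w=0$. This is an ordinary differential equation, so $\hat w$ extends holomorphically to $\Re z>-1$.

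The operators $\cL_\theta=-e^{-2\theta}\partial_\rho^2+\cG(e^\theta\rho)$, from $H^2\cap H_0^1$ to $L^2$, are holomorphic in $|\Im\theta|<\pi/2$. If $0\le\Im\theta\le\pi/4$, then \eqref{diss} gives $\Im\la(\cL_\theta-\tau)f,f\ra\le-\|f\|^2$, and the adjoint satisfies the opposite inequality. So $\cL_\theta-\tau$ is invertible, with inverse of norm at most $1$ on $L^2$. With $f_\tau=e^{-\rho}\hat w(\tau,0)$, the identity
\[
\hat w(\tau,e^\theta\,\cdot)=f_\tau-(\cL_\theta-\tau)^{-1}\big[(-e^{-2\theta}\partial_\rho^2+\cG(e^\theta\rho)-\tau)f_\tau\big]
\]
holds for real $\theta$, and hence in this strip. Thus the $H^2$ norms of $\hat w$ on the rays $0\le\arg z\le\pi/4$ decrease rapidly in $\tau$, uniformly in the ray. Inverting the transform, we find that $w(t,\cdot)$ is holomorphic in this sector, and bounded and $C^1$ on its closure. The function $W_+(t,\rho)=w(t,e^{i\pi/4}\rho)$ is smooth in $t$ with values in $H^2$, and it vanishes to infinite order at $t=0$.

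\emph{The formula.} Cauchy's formula for $k(z/\sigma)w(z)$ in the sector gives $\frac12w_+=\cK w_++\cC W_+$. By the symmetry above, $\frac12w_-=-\cK w_-+\overline{\cC W_-(1-t)}$. Adding these and using $w_+-w_-=V_--V_+$ gives \eqref{formula}.

\emph{Estimates on the ray.} The function $W=W_+$ solves $\partial_tW=W''-i\cG(e^{i\pi/4}\rho)W$. By \eqref{diss}, $\frac d{dt}\|gW\|^2\le2\|g'W\|^2$ for real weights $g(\rho)$ with $g(0)=0$. Take $g=(\rho/(1+\epsilon\rho))^j$, $j=1,2$, and let $\epsilon\to0$. This gives
\[
\|\rho^2W\|_{L^\infty(0,T;L^2)}\lesssim\|W\|_{L^2(0,T;L^2)},\qquad T\le1 .
\]
By \eqref{diag}, equation \eqref{ray} therefore holds with $\|\cE\|_{L^2(0,T)}\lesssim\|W\|_{L^2(0,T)}$. The boundary condition is $W(t,0)=-V_+(t,0)$ if $B=D$, and $W'(t,0)=-e^{i\pi/4}V_+'(t,0)$ if $B=N$. Apply Lemma \ref{half} for each $\zeta$, integrate over $Z$ and use \eqref{Nv}:
\[
\|W(T)\|^2\lesssim1+\int_0^T\|W\|^2dt .
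\]
Gronwall's lemma gives $\|\cE\|\lesssim1$. Lemma \ref{half} with $T=1$ then gives \eqref{rayest}.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{s3}
Write $L=L(\delta)$ and $\delta_*=h^{-1/2}\delta$. The hypothesis reads $L\lesssim\delta_*^2$. With Lemma \ref{geom}(i), it implies $\delta\gtrsim h^{2/3}$ and $L\gtrsim h^{1/3}$. For the upper bound we may assume that $h$ is small, since otherwise $L\gtrsim1$ and \eqref{ls} suffices.

Choose $b_0,b_1$ supported in $(0,\infty)$, with $b_0=1$ on $[c_1/2,C_1]$. By Lemma \ref{easy}, $(1-\beta_0)\tilde u$ has squared norm $O(\delta h+h^3)=O(hL)$ on $\R\times\Omega_\delta$. By Lemma \ref{red}(i), it remains to show that, for $U$ as in Proposition \ref{rep},
\begin{equation}\label{goal}
\int_0^1\!\!\int_0^{\delta_*}\|\beta_1U\|^2\,d\sigma\,dt\lesssim L .
\end{equation}
By \eqref{fbi}, $\cT_t\beta_1=b_1(|\eta|^2)\cT_t+O(h^{1/2})$, where $\pi\zeta=(y,\eta)$. The error contributes $O(h)$ to squared norms and can be ignored. If $|\eta|^2\in\supp b_1$, then $\phi_t(\pi\zeta)$ follows a geodesic at speed $\simeq1$. By Lemma \ref{geom}(iii), for a suitable constant $C$,
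\begin{equation}\label{turn}
\int_Ja_\zeta\gtrsim\delta_*/L\quad\text{on every interval $J$ of length }CL .
\end{equation}

\begin{lemma}\label{freecollar}
Estimate \eqref{goal} holds with $U$ replaced by a free solution $V$ with $\|V(0)\|_\cX\lesssim1$, for every $\delta>0$ such that $L(\delta)\lesssim\lambda\delta^2$.
\end{lemma}
\begin{proof}
If $\delta_*\le1$, this follows from \eqref{Nv}, \eqref{turn} and Lemma \ref{collar}. If $\delta\ge s_0/2$ it is trivial. Suppose then that $h^{1/2}\le\delta\le s_0/2$.

Take $v$ as in Lemma \ref{red}(ii), with $\chi_1$ compactly supported and equal to $1$ on $[0,1]$. Since $\beta_1$ localizes to tangential frequencies $\simeq\lambda$, the pseudodifferential calculus shows that the part of $v$ with Euclidean frequency $|\xi|\le2c\lambda$ is $O(h)$ in $L^2$, for small $c$. By Duhamel's formula, it is enough to prove
\[
\int_0^h\|e^{it\Delta}f\|_{L^2(\Omega_\delta)}^2dt\lesssim hL\|f\|^2\qquad\text{when }\supp\hat f\subset\{|\xi|\ge c\lambda\}.
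\]
Let $g$ be a normalized Gaussian of width $h^{1/2}$, and put $H(x,\xi)=(2\pi)^{-d}|\la f,e^{i\xi\cdot}g(\cdot-x)\ra|^2$. Let $S=\{|s|\le2\delta\}$. Galilean invariance and Plancherel's theorem give, for $0\le t\le h$,
\[
\iint1_S(x+2t\xi)H\,dx\,d\xi=\int_S|e^{it\Delta}f|^2*|e^{it\Delta}g|^2\gtrsim\|e^{it\Delta}f\|^2_{L^2(\Omega_\delta)} .
\]
A line meets $S$ in at most two segments, each of length at most $4L$ by Lemma \ref{geom}(ii). The total mass of $H$ is $\|f\|^2$, and its mass in $|\xi|\le c\lambda/2$ is $O(h^\infty)\|f\|^2$. Integration in $t$ finishes the proof.
\end{proof}

Since $L(2^j\delta)\le2^{j+1}L$, the lemma applies to each width $2^j\delta$, $j\ge0$. Summing over $j$,
\[
\int_0^1\!\!\int_0^\infty\la\sigma/\delta_*\ra^{-2}\|\beta_1V_\pm\|^2\,d\sigma\,dt\lesssim L .
\]
As $\cK$ is bounded with this weight, the first two terms of \eqref{formula} satisfy \eqref{goal}. Next, \eqref{turn} and $L\lesssim\delta_*^2$ imply $\bar r_\zeta\lesssim L^{1/2}$ for the relevant $\zeta$. So \eqref{rayest} gives $\|\beta_1W_\pm\|^2_{L^2L^2}\lesssim L$. This proves \eqref{goal}, and hence \eqref{smooth}.

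We turn to the lower bound. The proof of Lemma \ref{geom}(ii), followed by a translation by $\frac\delta2\nu(y_0)$, gives a segment of length $L/8$ in $\{\delta/2\le s\le3\delta/4\}$. Let $x_0$ be an endpoint and $e$ its direction. With $g\in C_0^\infty(B(0,1/4))$ and $\|g\|=1$, set
\[
u^a=\delta^{-d/2}e^{i\lambda x\cdot e-i\lambda^2t}g\big((x-x_0-2\lambda te)/\delta\big).
\]
For $0\le t\le\epsilon hL$, this function is supported in the interior of $\Omega_\delta$, and $\|(i\partial_t+\Delta)u^a\|\lesssim\delta^{-2}$. It is therefore within $O(\epsilon)$ of $e^{it\Delta_B}u^a(0)$ in $L^2$. Also $\|(\Delta+\lambda^2)u^a(0)\|\lesssim\lambda^{5/3}$, so $\psi(-h^2\Delta_B)u^a(0)=\psi(1)u^a(0)+O(h^{1/3})$. Fixing a small $\epsilon$ gives the lower bound. \qed

\section{Estimates away from the obstacle}\label{s4}
\begin{prop}\label{away}
If $\chi_0\in C_0^\infty(\R^d)$ equals $1$ near $\Theta$ and $\lambda\ge1$, then $\|(1-\chi_0)u\|_{L^pL^q}\lesssim1$.
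\end{prop}
\begin{proof}
The function $v=(1-\chi_0)u$ solves the Schr\"odinger equation on $\R^d$ with source $F=-[\Delta,\chi_0]u$, and $\|F\|_{L^2L^2}\lesssim\lambda^{1/2}$ by \eqref{ls}. Let $P=\tilde\psi(-h^2\Delta)$, where $\tilde\psi\in C_0^\infty((0,\infty))$ equals $1$ near $\supp\psi$. Since $P|D|^{-1/2}=O(\lambda^{-1/2})$ on $L^q$, fact (b) bounds $Pv$. On the space-time spectrum of $(1-P)v$ we have $|\tau+|\xi|^2|\gtrsim\lambda^2+|\xi|^2$. Thus $\|(1-P)v\|_{L^2H^1}\lesssim\lambda^{-1/2}$, and \eqref{gn} applies.
\end{proof}

\begin{prop}\label{low}
For any fixed $\lambda_0$, we have $\|u\|_{L^pL^q}\lesssim1$ uniformly in $0<\lambda\le\lambda_0$.
\end{prop}
\begin{proof}
After a dilation, the frequency is $1$ and the obstacle is $\lambda\Theta$. Suppose that the cutoff resolvent outside $\lambda\Theta$ is bounded uniformly for $\lambda\le\lambda_0$ and $\mu^2\in\supp\psi$. Then $\|\chi u\|_{L^2H^1}\lesssim1$ for $\chi\in C_0^\infty(\R^d)$, and we conclude by \eqref{gn} and the proof of Proposition \ref{away}.

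By (a), uniformity can fail only along a sequence $\lambda_n\to0$, $\mu_n\to\mu>0$. In that case there are outgoing solutions of $(\Delta_B+\mu_n^2)w_n=f_n$ outside $\lambda_n\Theta$, with $f_n$ supported in a ball $B_R$, $\|f_n\|\to0$ and $\|w_n\|_{L^2(B_{R+2})}=1$. Let $\chi_0\in C_0^\infty(B_{R+1})$ equal $1$ on $B_R$. Then $(1-\chi_0)w_n$ is the free outgoing resolvent applied to $-[\Delta,\chi_0]w_n$, so it is bounded in $H^2_{\rm loc}$. Integrating by parts, we see that $w_n$ is locally bounded in $H^1$ up to the obstacle, and hence in $L^q$.

A subsequence of the extensions by zero therefore converges in $L^2(B_{R+2})$ to some $w\ne0$. This limit is an outgoing solution of $(\Delta+\mu^2)w=0$ on $\R^d\setminus\{0\}$, with $\nabla w\in L^2$ near $0$. A point has zero capacity, so $w$ solves the equation on $\R^d$. Hence $w=0$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{s5}
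By (d), Minkowski's inequality and Section \ref{s4}, it suffices to prove $\|\tilde u\|_{L^pL^q}\lesssim1$ for small $h$. Choose now $b_0=1$ on $[0,C_1]$. Lemma \ref{easy}(i) and \eqref{gn} bound $(1-\beta_0)\tilde u$. Since $p\ge2$, Lemma \ref{red}(i) reduces the rest to
\begin{equation}\label{goal2}
\|\beta_1U\|_{L^p(0,1;L^q([0,2h^{-1/2}]\times\Gamma))}\lesssim h^{-1/p_0},
\end{equation}
for $U$ as in Proposition \ref{rep}.

By Lemma \ref{red}(ii) and the Euclidean estimate, $\la h^{1/2}\sigma\ra^{-N}\beta_1V_\pm$ is $O(h^{-1/p_0})$ in $L^p(0,1;L^q(\R_+\times\Gamma))$. As $\cK$ is bounded with this weight, the first two terms of \eqref{formula} satisfy \eqref{goal2}. The operator $\beta_1$ is uniformly bounded on $L^q(\Gamma)$, so the next lemma completes the proof.

\begin{lemma}
For $W=W_\pm$, we have $\|\cC W\|_{L^p(0,1;L^q(\R_+\times\Gamma))}\lesssim h^{-1/p_0}$.
\end{lemma}
\begin{proof}
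Let $e_R(t,\zeta)$ be the local energy of $\bW$ defined before Lemma \ref{aver}, and $E_R=\int_Z\int_0^1e_R\,dt\,d\zeta$. Since $\rho^{-2}+a\rho\ge1$, \eqref{rayest} gives $\int_0^\infty E_R\,dR/R\lesssim1$. Let $f$ be supported in $[1/2,2]$, with $\|f\|_{C^1}\le1$ and $\int f=0$. Put $M_R(t)=R^{-1/2}\int f(\rho/R)W(t,\rho)\,d\rho$. We claim that
\begin{equation}\label{MR}
R^{\frac1q-\frac12}\|M_R\|_{L^p(0,1;L^q(\Gamma))}\lesssim h^{-1/p_0}E_R^{1/2}.
\end{equation}
Cut $[0,1]$ into intervals $J$ of length between $\min(R^2,1)$ and $2\min(R^2,1)$. Then $\int_J(R^{-2}+a_\zeta R)\ge1$. As $\cT$ is an isometry, Lemma \ref{aver} gives
\[
\|e^{-ith\Delta_\Gamma}M_R\|_{V^2(J)}^2\le\int_Z\|(\cT_tM_R)(\zeta)\|^2_{V^2(J)}\,d\zeta\lesssim\int_Z\int_Je_R .
\]
Apply \eqref{v2}, and then H\"older's inequality on $J$, which yields the factor $|J|^{\frac1p-\frac1{p_0}}\lesssim R^{\frac12-\frac1q}$. Summing over $J$, with $p\ge2$, proves \eqref{MR}.

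Now let $g_j=(\sigma\partial_\sigma)^j\cC W$, $j=1,2$. Hardy's inequality gives $\|\cC W\|_{L^q}\lesssim\|g_1\|_{L^q}$. On each dyadic interval, $\sup|g_1|\lesssim\int(|g_1|+|g_2|)\,d\sigma/\sigma$. Since $p,q\ge2$, it follows that
\begin{equation}\label{sq}
\|\cC W\|_{L^pL^q}^2\lesssim\sum_{j=1,2}\int_0^\infty\sigma^{2/q}\|g_j(\sigma)\|^2_{L^p(0,1;L^q(\Gamma))}\frac{d\sigma}\sigma .
\end{equation}
We have $g_j(\sigma)=\sigma^{-1}\int K_j'(\rho/\sigma)W(\rho)\,d\rho$, where $K_j$ is smooth and all its derivatives vanish faster than any power at $0$ and at $\infty$. Decomposing $K_j$ dyadically, we write $g_j(\sigma)=\sum_{l\in\mathbb Z}\epsilon_l(2^l\sigma)^{-1/2}M_{2^l\sigma}$. Here $\epsilon_l=O(2^{-N|l|})$ for every $N$, and each term is built from a function $f$ as above. So \eqref{MR} bounds the right side of \eqref{sq} by $Ch^{-2/p_0}\int E_R\,dR/R$.
\end{proof}

\section{Applications}\label{s6}
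\subsection{Proof of Theorem \ref{thm3}}
Let $q=2+4/d$. By Theorem \ref{thm2}, duality and \cite{CK}, the Duhamel operator maps $L^{q'}(\R\times\Omega)$ to $L^q(\R\times\Omega)\cap C_b(\R;L^2)$. By H\"older's inequality,
\[
\big\||u|^{4/d}u-|v|^{4/d}v\big\|_{L^{q'}}\lesssim(\|u\|_{L^q}+\|v\|_{L^q})^{4/d}\|u-v\|_{L^q}.
\]
So the integral equation is a contraction on a small ball of $L^q(\R\times\Omega)$. The same inequality on short intervals gives uniqueness. Since the nonlinearity lies in $L^{q'}(\R\times\Omega)$, $e^{-it\Delta_B}u(t)$ converges in $L^2$ as $t\to\pm\infty$. \qed

\subsection{Convexity is necessary}
The obstruction is the whispering gallery phenomenon, as in \cite{IvC}. We include a short proof.
\begin{prop}\label{nec}
Let $\Theta$ be the closure of a bounded connected open set with smooth boundary. If \eqref{stri} holds for one boundary condition and one admissible pair with $q>2$, then $\Theta$ is convex.
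\end{prop}
\begin{proof}
A closed, connected, locally convex set is convex. So if $\Theta$ is not convex, there is a unit tangent vector $e$ with $\la\kappa e,e\ra=-c<0$. Use Fermi coordinates $y=(y_1,y')$ on $\Gamma$ along the geodesic with initial velocity $e$. The tangential coefficients of $\Delta$ satisfy $g^{ij}=\delta^{ij}+O(s+|y'|^2)$ and $g^{11}=1+2cs+O(s|y|+s^2+|y'|^2)$.

Let $A_0$ be a normalized eigenfunction of $-\partial_\sigma^2+2c\sigma$ on $\R_+$ with boundary condition $B$, and let $E$ be its eigenvalue. For $f\in\mathcal S(\R^{d-1})$ and $\epsilon=\lambda^{-2/3}$, consider
\[
\epsilon^{-d/2}e^{i\lambda y_1-i\lambda^2t-iEt/\epsilon^2}A_0(s/\epsilon)\,(e^{it\epsilon^{-2}\Delta}f)\big((y-2\lambda te)/\epsilon\big),
\]
multiplied by fixed cutoffs in $s$ and $y$. For fixed $T$ and $0\le t\le T\epsilon^2$, the operator $\epsilon^2(i\partial_t+\Delta)$ maps this function to $O(\lambda^{-1/3})$ in $L^2$. Apply \eqref{stri} and Duhamel's formula, let $\lambda\to\infty$, and then let $T\to\infty$. We obtain $\|e^{it\Delta}f\|_{L^p(\R_+;L^q(\R^{d-1}))}\lesssim\|f\|$. This contradicts scaling in dimension $d-1$.
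\end{proof}

\section{Appendix}
Here $a\ge1$ is smooth and bounded, $A(t)=\int_0^ta$, and $P_a$, $r$, $N(v)$ are as in Section \ref{s2}. \emph{No constant depends on $a$.} By \eqref{r} and inclusion of intervals, $\ell=r^2$ is $1$-Lipschitz.

\subsection{The equation on the line}
Let $v$ be smooth and supported in $[-1,2]\times[-5,5]$. Write $P_av=F=F_0+F_1$ with norms $O(N(v))$, as in the definition of $N(v)$. A hat denotes the Fourier transform in $\sigma$. We have $\frac d{dt}|\hat v(t,\xi+A(t))|^2\le2|\hat F\hat v|(t,\xi+A(t))$. Therefore
\begin{equation}\label{Phi}
\Phi(\xi):=\sup_t|\hat v(t,\xi+A(t))|\quad\text{satisfies}\quad\|\Phi\|_{L^2}\lesssim N(v).
\end{equation}
Fix a real $\varphi\in C_0^\infty((-3,3))$ equal to $1$ on $[-2,2]$. For $R=R(t)$ put
\[
v_R(t,x)=R^{1/2}v(t,Rx),\qquad\Lambda_R(t)=\|\la\xi\ra^{-2}\widehat{v_R}(t)\|_{L^{3/2}} .
\]
\begin{lemma}\label{mor}
If $0<R(t)\le1$ and $R^2$ is $1$-Lipschitz, then
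\[
\int R^{-2}\|\varphi v_R\|^2_{H^{1/2}}\,dt\lesssim N(v)^2+\int R^{-2}\Lambda_R^2\,dt .
\]
\end{lemma}
\begin{proof}
Let $\omega,\tilde\varphi$ be as in \eqref{id}, $H=\sgn D$, and $g=\omega(\sigma/R)v$. Then
\[
\frac d{dt}\la Hg,g\ra=\frac a\pi|\hat g(t,0)|^2+2\Im\la P_ag,Hg\ra\ge2\Im\la P_ag,Hg\ra .
\]
Put $f=\varphi v_R$ and $b=-\tilde\varphi^2-iR\dot Rx$, which is bounded on $\supp f$. By \eqref{id}, the right side equals
\[
2\Im\la\omega(\sigma/R)F,Hg\ra+2R^{-2}\Im\big\la(2\partial_x+b)f,\;Hf+[\tilde\varphi,H]\omega v_R\big\ra .
\]
The first term has time integral $O(N(v)^2)$. This is clear for $F_0$. For $F_1$, take $\chi_2\in C_0^\infty(\{|\sigma|>3\})$ equal to $1$ near $\{4\le|\sigma|\le5\}$. The function $\omega(\sigma/R)$ is locally constant on $\supp\chi_2$, and $[\chi_2,H]$ maps $L^2$ to $H^1$. Hence $\|\chi_2Hg\|_{H^{1/2}}\lesssim\|v\|_{H^{1/2}}$.

On the Fourier side, the kernel of $[\tilde\varphi,H]$ vanishes unless $\xi\xi'\le0$, so it decreases rapidly in $|\xi|+|\xi'|$. Also $\hat\omega$ is a multiple of the Dirac mass plus $\mathrm{p.v.}\,\widehat{\omega'}(\xi)/(i\xi)$. By the $L^{3/2}$ boundedness of the Hilbert transform,
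\[
\|[\tilde\varphi,H]\omega v_R\|_{H^1}\lesssim\|\la\xi\ra^{-2}\widehat{\omega v_R}\|_{L^{3/2}}\lesssim\Lambda_R .
\]
Moreover $|\hat f(\xi)|\lesssim\la\xi\ra^2\Lambda_R$, so $\|f\|^2\le\epsilon\||D|^{1/2}f\|^2+C_\epsilon\Lambda_R^2$. The second term is thus at least
\[
R^{-2}\big(4\||D|^{1/2}f\|^2-C\|f\|^2-C\Lambda_R^2\big)\ge R^{-2}\big(\|f\|^2_{H^{1/2}}-C'\Lambda_R^2\big).
\]
Integrate in $t$.
\end{proof}

\begin{lemma}\label{collar}
Suppose that $0<\delta_*\le1$, $L\lesssim\delta_*^2$, and $\int_Ja\gtrsim\delta_*/L$ on every interval of length $CL$. Then $\iint_{|\sigma|\le\delta_*}|v|^2\lesssim L\,N(v)^2$.
\end{lemma}
\begin{proof}
Let $\xi_0=\delta_*/L\gtrsim1/\delta_*$ and $I(t)=\|\la D/\xi_0\ra^{-1}v(t)\|^2$. The hypothesis gives $\int\la(\xi+A(t))/\xi_0\ra^{-2}dt\lesssim L$ for every $\xi$. So $\int I\,dt\lesssim LN(v)^2$ by \eqref{Phi}. Take $R=\delta_*$. H\"older's inequality gives $\Lambda_R^2\lesssim I$, so Lemma \ref{mor} gives $\int\|\varphi v_R\|_{H^{1/2}}^2dt\lesssim\delta_*^2N(v)^2$. Finally, splitting frequencies at $\delta_*\xi_0$ yields $\|\varphi v_R\|^2\lesssim(\delta_*\xi_0)^{-1}\|\varphi v_R\|^2_{H^{1/2}}+I$.
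\end{proof}

\begin{lemma}\label{carl}
At the critical radius, $\int r^{-2}\|\varphi v_r\|^2_{H^{1/2}}\,dt\lesssim N(v)^2$.
\end{lemma}
\begin{proof}
We must bound $\int\ell^{-1}\Lambda_r^2\,dt$. Let $\mathcal M$ be the Hardy--Littlewood maximal operator, and $\Psi(t')=\big(\mathcal M(\Phi^{3/2})(-A(t'))\big)^{4/3}$. By the maximal theorem and \eqref{Phi}, $\int\Psi a\,dt'\lesssim N(v)^2$. Since $|\hat v(t,\xi)|\le\Phi(\xi-A(t))$, we have $\Lambda_r(t)^2\lesssim r(t)^{-1}\Psi(t')$ whenever $|A(t')-A(t)|\le1/r(t)$. Define
\[
E_t=\Big\{t':\ |t'-t|\le\ell(t),\ \ \frac1{4r(t)}\le|A(t')-A(t)|\le\frac1{2r(t)}\Big\}.
\]
By \eqref{r}, $\int_{E_t}a\ge1/(4r(t))$. Hence $\Lambda_r(t)^2\lesssim\int_{E_t}\Psi a\,dt'$, and it suffices to show that $\int1_{\{t'\in E_t\}}\,dt/\ell(t)\lesssim1$ for each $t'$.

Suppose that $t'\in E_{t_1}\cap E_{t_2}$, with $t_1,t_2$ on the same side of $t'$ and $r(t_1)<r(t_2)/2$. Then $|A(t_1)-A(t')|>|A(t_2)-A(t')|$, so $t_2$ lies between $t'$ and $t_1$. This gives $|t_2-t_1|\le\ell(t_1)$ and $\ell(t_2)\le2\ell(t_1)$, a contradiction. So on each side of $t'$, the relevant values of $\ell(t)$ differ by a factor of at most $4$. As $|t-t'|\le\ell(t)$, the integral is at most $8$.
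\end{proof}

Since $\ell$ is Lipschitz, we can cover $\R$ by intervals $J_j=\{|t-t_j|\le r_j^2/4\}$, $r_j=r(t_j)$, whose doubles $2J_j$ have bounded overlap. Take a subordinate partition of unity with $|\dot\vartheta_j|\lesssim r_j^{-2}$. On $2J_j$ we have $\frac12\le r^2/r_j^2\le\frac32$, and $r_j\int_{2J_j}a\le1$. Fix $\varphi_0\in C_0^\infty((-1,1))$ equal to $1$ on $[-\frac12,\frac12]$. We shall use that multiplication by the indicator function of a half-line is bounded on $\dot H^{\pm1/4}(\R)$.

\begin{lemma}\label{trace}
There are numbers $n_j$ with $\sum n_j^2\lesssim N(v)^2$ such that
\[
\|\vartheta_jv(\cdot,0)\|_{\dot H^{1/4}}+\|\vartheta_jv'(\cdot,0)\|_{\dot H^{-1/4}}\lesssim n_j .
\]
\end{lemma}
\begin{proof}
Let $n_j^2=\int_{J_j}(r^{-2}\|\varphi v_r\|_{H^{1/2}}^2+\|F_0\|^2)\,dt$, which is summable by Lemma \ref{carl}. Put $f=\vartheta_j(t)\varphi_0(\sigma/r_j)v$. The two trace norms are invariant under the $L^2$-normalized parabolic scaling, so we rescale to $r_j=1$. Then $\int_{J_j}a\le1$, and $\|f\|_{L^2H^{1/2}}+\|P_af\|_{L^2H^{-1/2}}\lesssim n_j$. The mass identity gives $\|f\|_{L^\infty L^2}\lesssim n_j$, and hence $\|a\sigma f\|_{L^1L^2}\lesssim n_j$. Thus
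\[
(i\partial_t+\partial_\sigma^2)f=F^\flat+F^\sharp,\qquad\|F^\flat\|_{L^1L^2}+\|F^\sharp\|_{L^2H^{-1/2}}\lesssim n_j,
\]
where $F^\sharp=2\vartheta_j\varphi_0'v'$ is supported in $\frac12\le|\sigma|\le1$.

For $e^{it\partial_\sigma^2}f_0$, both trace norms are $O(\|f_0\|)$ by Plancherel's theorem. Duhamel's formula and the multiplier property then handle $F^\flat$. Let $\mathcal F^\sharp(\tau)=\int e^{it\tau}F^\sharp dt$. The contribution of $F^\sharp$ to $f(\cdot,0)$ has time Fourier transform
\[
\int\frac{e^{i\mu|\sigma|}}{2i\mu}\,\mathcal F^\sharp(\tau,\sigma)\,d\sigma,\qquad\mu^2=\tau,\quad\Im\mu\ge0 .
\]
For $f'(\cdot,0)$ there is an extra factor $-i\mu\sgn\sigma$. After multiplication by $|\tau|^{1/4}$ and $|\tau|^{-1/4}$ respectively, both are $O(|\tau|^{-1/4}\la\tau\ra^{1/4}\|\mathcal F^\sharp(\tau)\|_{H^{-1/2}})$. This is $O(n_j)$ in $L^2(d\tau)$, by Plancherel's theorem for $|\tau|\ge1$ and by the bounded time support for $|\tau|\le1$.
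\end{proof}

\subsection{The equation on the complex ray}
Let $\mathcal Q=\partial_t-\partial_\rho^2+e^{-i\pi/4}a(t)\rho$ on $\rho>0$. If $\mathcal QW=S$, define the local energy
\[
e_R(t)=\int_{R/2}^{2R}\Big(|W'|^2+a\rho|W|^2+\frac{|S|^2}{\rho^{-2}+a\rho}\Big)d\rho .
\]
\begin{lemma}\label{aver}
Let $f$ be supported in $[1/2,2]$ with $\|f\|_{C^1}\lesssim1$. Put $m(t)=R^{-1/2}\int f(\rho/R)W\,d\rho$ and $\mu(t)=R^{-2}+a(t)R$. Then
\[
aR|m|^2+|\dot m|^2/\mu\lesssim e_R .
\]
If moreover $\int f=0$ and $\int_J\mu\ge1$, then $\|m\|_{V^2(J)}^2\lesssim\int_Je_R$.
\end{lemma}
\begin{proof}
The first bound follows from the equation, one integration by parts and the Cauchy--Schwarz inequality. If $\int f=0$, Poincar\'e's inequality gives $R^{-2}|m|^2\lesssim e_R$ as well. In the variable $\tau=\int\mu\,dt$, the squared $H^1$ norm of $m$ is then $O(\int_Je_R)$, on an interval of length at least $1$.

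On such an interval $H^1\subset V^2$ uniformly. Indeed, increments over subintervals of length at most $1$ are bounded by Cauchy--Schwarz. For the others, bound $|m|$ at each endpoint by the $H^1$ norm on a unit interval containing it. These unit intervals have bounded overlap.
\end{proof}

\begin{lemma}\label{half}
Let $T\le1$, and let $W\in C^1([0,T];H^2(\R_+))$, with $\rho^2W\in L^\infty L^2$, solve $\mathcal QW=\cE$, $W(0)=0$. Suppose that either $W(t,0)=v(t,0)$ or $W'(t,0)=v'(t,0)$, where this boundary datum vanishes to infinite order at $t=0$. Then, with norms over $(0,T)\times\R_+$,
\[
\|W\|_{L^\infty L^2}+\|W'\|+\|\sqrt{a\rho}\,W\|+\bar r^{\,-1}\|W\|\lesssim\mathcal N:=N(v)+\|\cE\| .
\]
\end{lemma}
\begin{proof}
\emph{Lifting the boundary datum.} Let $Y_j$ solve $\partial_tY_j=Y_j''$ and vanish for $t<0$, with Dirichlet datum $1_{t>0}\vartheta_jv(t,0)$ or Neumann datum $1_{t>0}\vartheta_jv'(t,0)$. Its time Fourier transform is a multiple of $e^{-\rho\sqrt{i\tau}}$. By Lemma \ref{trace}, $\|Y_j(\cdot,0)\|_{\dot H^{1/4}}+\|Y_j'(\cdot,0)\|_{\dot H^{-1/4}}\lesssim n_j$. The energy identity and the multiplier property then give $\|Y_j\|_{L^\infty L^2}+\|Y_j'\|\lesssim n_j$.

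Take $\tilde\vartheta_j$ supported in $2J_j$, equal to $1$ on $J_j$, with derivative $O(r_j^{-2})$. Put $Y=\sum\tilde\vartheta_j(t)\varphi_0(2\rho/r_j)Y_j$. This function has the required boundary datum and is supported in $\rho\le r(t)$. Using $r_j\int_{2J_j}a\le1$, we find
\[
\|Y\|_{L^\infty L^2}+\|Y'\|+\|\sqrt{a\rho}\,Y\|+\|r^{-1}Y\|\lesssim\mathcal N,
\]
\[
-\mathcal QY=r^{-1}1_{\rho\le r}S_1+\sqrt{a\rho}\,S_2,\qquad\|S_1\|+\|S_2\|\lesssim\mathcal N .
\]
Extend $\cE$ by zero. Let $X$ be the variational solution on $\R\times\R_+$ of $\mathcal QX=\cE-\mathcal QY$, with homogeneous boundary condition and $X=0$ for $t<0$. By uniqueness, $W=X+Y$ on $(0,T)$. Put $\mathcal D=\|X'\|+\|\sqrt{a\rho}\,X\|<\infty$. Since $a\ge1$, we have $\|X\|\lesssim\mathcal D$.

\emph{A Hardy inequality.} We claim that
\begin{equation}\label{hardy}
\|r^{-1}1_{\rho\le r}X\|\lesssim\mathcal D+\mathcal N .
\end{equation}
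The integrand defining $e_R$ for $X$ has total integral $O(\mathcal D^2+\mathcal N^2)$. Fix $t$, and apply Lemma \ref{aver} to $X$ with $R=r(t)$ and $\int f=1$. On $J=[t-\ell(t),t+\ell(t)]$ we have $\int_JaR=1$ and $\int_J\mu=3$. Therefore
\[
|m(t)|^2\lesssim\int_JaR|m|^2+\Big(\int_J|\dot m|\Big)^2\lesssim\int_Je_R .
\]
By Poincar\'e's inequality,
\[
\frac1{\ell(t)}\int_0^{r(t)}|X(t)|^2d\rho\lesssim\|X'(t)\|^2+\frac1{\ell(t)}\int_Je_{r(t)}(t')\,dt' .
\]
Integrate in $t$. A point $(t',\rho)$ contributes to the last term only if $\ell(t)\simeq\rho^2$ and $|t-t'|\lesssim\rho^2$. This set of $t$ has bounded $dt/\ell(t)$ measure, which proves \eqref{hardy}.

\emph{The energy estimate.} Since $\Re e^{-i\pi/4}>0$, the energy identity and \eqref{hardy} give
\[
\|X\|_{L^\infty L^2}^2+\mathcal D^2\lesssim\mathcal N(\mathcal D+\mathcal N).
\]
This bounds the first three terms in the statement. It also gives $\|W\|+\|r^{-1}1_{\rho\le r}W\|\lesssim\mathcal N$.

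\emph{The last term.} For each $t$,
\[
\int_0^{2\bar r}|W|^2d\rho\lesssim\frac{\bar r}r\int_0^r|W|^2d\rho+\bar r^2\|W'(t)\|^2,
\]
so $\|1_{\rho\le2\bar r}W\|\lesssim\bar r\mathcal N$. Let $g(\rho)$ vanish for $\rho\le\bar r$ and equal $1$ for $\rho\ge2\bar r$, with $|g'|\lesssim1/\bar r$. Then $n(t)=\|gW(t)\|^2$ satisfies $n(0)=0$ and
\[
\dot n\le-a\bar r\,n+2\|g'W\|^2+2\|\cE(t)\|\|W(t)\| .
\]
The last two terms have time integral $O(\mathcal N^2)$. By \eqref{r}, $\bar r\int_Ja\ge1$ on every interval $J$ of length $2\bar r^2$. Hence $\int_{t'}^\infty\exp(-\bar r\int_{t'}^ta)\,dt\lesssim\bar r^2$, and $\int_0^Tn\,dt\lesssim\bar r^2\mathcal N^2$.
\end{proof}

\end{document}
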